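\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\eu}{\mathfrak e}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\title{Sharp lifespan asymptotics for perturbations of the Einstein--de Sitter spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
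We study the Einstein equations for irrotational dust, with data that differ from those of the Einstein--de Sitter spacetime by a compactly supported perturbation of size $\ep$. No symmetry is assumed. We prove that the curvature blows up in finite time unless the perturbation is, to first order, a pure decaying mode. The lifespan is asymptotic to $c\,\ep^{-3/2}$ if the scalar curvature of the initial slice changes to first order. Otherwise gravitational waves cause the collapse, and the lifespan is asymptotic to $c\,\ep^{-3}$. In both cases $c$ is given by the collapse time of a solution to the Euler--Poisson system, to which the rescaled relativistic solution converges before that time. With a cosmological constant $\Lambda$, the transition from blow-up to global existence occurs at $\Lambda\approx\ep^3$ and $\Lambda\approx\ep^6$, respectively.
\end{abstract}

\noindent\textbf{AMS Classification (2020)} Primary: 35B44, 35Q76, 83F05; Secondary: 83C75

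\section{Introduction}

Since John's work \cite{Joh79} on $v_{tt}-\Delta v=|v|^p$, two questions have guided the study of nonlinear wave equations with data of size $\ep$: whether the solution blows up, and how its lifespan depends on $\ep$. The most precise answer to the second question identifies the limit of the rescaled lifespan with the blow-up time of a limit problem, as in Lindblad's theorem \cite{Lin90}.

The same questions have been asked on the Einstein--de Sitter (EdeS) spacetime, whose metric is $-\mathrm dt^2+t^{4/3}|\mathrm dx|^2$. For the equation
\begin{equation}\label{model}
\varphi_{tt}-t^{-4/3}\Delta\varphi+2t^{-1}\varphi_t=|\varphi|^p
\end{equation}
and its generalizations, Galstian and Yagdjian \cite{GY20} proved blow-up below the larger of two exponents. Palmieri \cite{Pal20} treated the critical cases and gave upper bounds for the lifespan; see also \cite{TW20}. Derivative nonlinearities are studied in \cite{HHP21,COR26}, and sharp lifespans for plane symmetric fluids on decelerated backgrounds in \cite{OO26}.

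In these works the metric is prescribed. However, the EdeS metric is itself a solution of a nonlinear hyperbolic system, namely the case $\Lambda=0$ of the Einstein equations for dust,
\begin{equation}\label{einstein}
\Ric(\mathbf g)-\tfrac12R(\mathbf g)\,\mathbf g+\Lambda\mathbf g=\rho\,\mathbf u\otimes\mathbf u .
\end{equation}
The linear part of \eqref{model} is the equation for its gravitational waves. Here we answer the two questions for \eqref{einstein}, in the case of irrotational dust.

This is the problem of gravitational instability in cosmology, and much is known about it formally. Lifshitz \cite{Lif46} found that linear density perturbations grow like $t^{2/3}$, which suggests the time scale $\ep^{-3/2}$. Second order expansions show that gravitational waves excite this mode \cite{Tom67,MMB98}. The Newtonian approximation in comoving coordinates is derived in \cite{MT96}. The scaling $\Lambda\approx\ep^3$ is the one in Weinberg's bound \cite{Wei87}, which was obtained from a spherical model.

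On the rigorous side, there are explicit collapsing solutions \cite{Tol34,Sze75}, and Raychaudhuri's equation bounds the collapse time of a bound fluid element from above \cite{Ray55,BJ94}. Dust solutions are future stable for fixed $\Lambda>0$ \cite{HS15} and near the Milne model \cite{FOW24}. Cosmological Newtonian limits for suitably prepared data are justified in \cite{Oli15,LO18}, and a weakly nonlinear Newtonian instability is proved in \cite{LS22}. We know of no earlier result that controls general irrotational perturbations of the EdeS solution to \eqref{einstein} until they become large.

There are two difficulties. First, the sharp lifespan requires energy estimates that lose nothing over the linear growth rate, although the waves travel an unbounded comoving distance as $\ep\to0$. Second, the exact asymptotics requires following the solution far from the background, up to the first singularity of the limit problem.

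\subsection{Notations}

We write $\eu$ for the Euclidean metric, $\eta_{ijl}$ for the alternating symbol and $R(h)$ for the scalar curvature of $h$. Repeated indices are summed. For symmetric tensors, $A\circ A'$ is the symmetric trace-free part of $AA'$, and $\curl A$ is the symmetric part of $\eta_{ilm}\nabla_lA_{mj}$. Any contraction of $A\otimes A'$ with constant coefficients is denoted by $A*A'$. We write $f\lesssim g$ for $f\leqslant Cg$, and $f\approx g$ for $f\lesssim g\lesssim f$.

Throughout, $0\leqslant\Lambda\leqslant1$. The background metric is $-\mathrm dt^2+a(t)^2\eu$, where
\[
a(1)=1,\qquad H\doteq\partial_ta/a>0,\qquad 3H^2=\tfrac43a^{-3}+\Lambda .
\]
Its density is $\frac43a^{-3}$. For $\Lambda=0$ this is the EdeS spacetime, with $a=t^{2/3}$ and $H=2/(3t)$.

\subsection{Main results}

For irrotational dust we use the proper time of the particles as time coordinate:
\begin{equation}\label{gauge}
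\mathbf g=-\mathrm dt^2+h(t),\qquad \mathbf u=\partial_t .
\end{equation}
We put $k\doteq\frac12\partial_th$, and denote by $\theta\doteq\tr k$ the expansion and by $\sigma\doteq k-\frac\theta3h$ the shear.

\begin{definition}
\emph{Data} consist of a smooth metric $h_0$ and a smooth symmetric tensor $\pi_0$ on $\R^3$, such that $h_0-\eu$ and $\pi_0$ vanish for $|x|\geqslant r_0$ and $k_0\doteq H(1)h_0+\pi_0$ satisfies the constraints
\[
\dv k_0=\mathrm d\tr k_0,\qquad 2\rho_0\doteq R(h_0)+(\tr k_0)^2-|k_0|^2-2\Lambda>0 .
\]
A \emph{solution} on $[1,T)$ is a smooth solution to \eqref{einstein}, \eqref{gauge} on $[1,T)\times\R^3$, with $(h,k,\rho)=(h_0,k_0,\rho_0)$ at $t=1$, which equals the background for $|x|\geqslant r_0+\int_1^ta^{-1}$. The \emph{lifespan} is the supremum of such $T$.
\end{definition}

\begin{remark}
We use the classical local theory \cite{FB58,Fri98}: smooth dust data with positive density that satisfy the constraints have a smooth development, which is geometrically unique in domains of dependence. The dust lines are the geodesics normal to the initial slice, and they provide the coordinates \eqref{gauge}. Thus $T>1$. If $T<\infty$, some dust line in the maximal globally hyperbolic development is future incomplete.
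\end{remark}

Let $(h_\ep,\pi_\ep)$ be a family of data, smooth in $(\ep,x)$ for small $\ep\geqslant0$, with $r_0$ fixed and equal to $(\eu,0)$ at $\ep=0$. A superscript $(j)$ denotes the coefficient of $\ep^j$. We say that the family is of
\begin{itemize}
\item \emph{type I} if $R(h_\ep)^{(1)}\not\equiv0$;
\item \emph{type II} if $R(h_\ep)^{(1)}\equiv0$, but $\Ric(h_\ep)^{(1)}\not\equiv0$ or $\curl\pi^{(1)}\not\equiv0$;
\item \emph{type III} otherwise.
\end{itemize}
Type I is the generic case. Families of type II carry gravitational waves, but no growing mode. In type III the metric is flat to first order and $\pi^{(1)}$ is a Hessian; this is the decaying mode of the linear theory. We set $\nu=1$ for type I and $\nu=2$ otherwise, and define the profile $P_\nu$ by
\begin{equation}\label{profiles}
P_1\doteq R(h_\ep)^{(1)},\qquad
P_2\doteq R(h_\ep)^{(2)}-|\sigma^{(1)}(1)|^2+\frac83\int_1^\infty t^{1/3}|\sigma^{(1)}(t)|^2\dd t .
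\end{equation}
Here $\sigma^{(1)}$ is the shear of the solution linearized at the EdeS spacetime.

The limit problem is the Euler--Poisson system in expanding coordinates, with time variable $b>0$:
\begin{equation}\label{EP}
\begin{gathered}
b\,\partial_b\bar\delta+\dv((1+\bar\delta)v)=0,\qquad b\,\partial_bv+v\cdot\nabla v+\tfrac12v=-\nabla\phi,\\
\Delta\phi=\tfrac32\bar\delta,\qquad \nabla\times v=0,\qquad \bar\delta\sim\tfrac9{40}\,bP\quad\text{as }b\to0 .
\end{gathered}
\end{equation}
In Proposition \ref{newton} we construct its solution in Lagrangian form, with flow map $\Phi(b,\cdot)$, on a maximal interval $(0,b_*(P))$.

\begin{theorem}\label{main}
Let $\Lambda=0$. For every family of data as above, the lifespan satisfies
\[
\lim_{\ep\to0}\ep^{3\nu/2}\,T(\ep)=b_*(P_\nu)^{3/2}\in(0,\infty],
\]
and the limit is finite for types I and II. Moreover, let $b_1<b_*(P_\nu)$ and $b=\ep^\nu t^{2/3}$. Then, as $\ep\to0$,
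\[
t^{-4/3}h(t)-\Phi(b)^*\eu\to0,\qquad \tfrac34t^2\rho(t)-\big(\det\partial\Phi(b)\big)^{-1}\to0,
\]
uniformly for $x\in\R^3$, $t\geqslant1$ and $b\leqslant b_1$.
\end{theorem}

\begin{theorem}\label{threshold}
For every family of type I or II there are $c,C,\ep_0>0$ such that, for $0<\ep\leqslant\ep_0$,
\[
T(\ep)\approx\ep^{-3\nu/2}\quad\text{if }0\leqslant\Lambda\leqslant c\,\ep^{3\nu},\qquad\quad T(\ep)=\infty\quad\text{if }C\ep^{3\nu}\leqslant\Lambda\leqslant1 .
\]
\end{theorem}

The lower bounds hold uniformly for all small data, whatever the size of their support.

\begin{theorem}\label{lower}
There are absolute constants $c,\ep_0>0$ with the following property. Suppose that
\[
\|h_0-\eu\|_{H^4}+\|\pi_0\|_{H^3}\leqslant\ep\leqslant\ep_0,
\]
and put $\kappa_0\doteq\|R(h_0)\|_{H^2}+\ep^2$. Then $T\geqslant c\,\kappa_0^{-3/2}$. If $\kappa_0\leqslant c\Lambda^{1/3}$, then $T=\infty$ and all causal geodesics are future complete.
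\end{theorem}

The last result needs no smallness. It shows that a finite lifespan is not an effect of the coordinates, and that any perturbation which spreads leads to a singularity.

\begin{theorem}\label{large}
\emph{(i)} If $T<\infty$, then the curvature tensor of $\mathbf g$, in an orthonormal frame parallel along the dust lines, is unbounded as $t\to T$.

\emph{(ii)} If $\Lambda=0$ and $T=\infty$, then $h=t^{4/3}\eu$ for all $t\geqslant1$ and $|x|\geqslant r_0$.
\end{theorem}

\begin{remark}
The pair $(\eu+\ep f,0)$ satisfies the constraints for any symmetric $f\in\mathcal C_0^\infty$ and small $\ep$. It is of type I if $\partial_i\partial_jf_{ij}\not\equiv\Delta\tr f$, and of type II if $f\neq0$ is trace-free and divergence-free. Type III must be excluded from the blow-up statements. Indeed, for radial $\chi\in\mathcal C_0^\infty(\R^3)$, Tolman's solution \cite{Tol34} $h=(\partial_rS)^2\mathrm dr^2+S^2g_{\mathbb S^2}$, with $S=r(t-\ep\chi(r))^{2/3}$, is global for small $\ep$.
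\end{remark}

Section \ref{S2} contains the energy estimates and the proofs of Theorems \ref{lower} and \ref{large}(i). In Section \ref{S3} we prove Theorems \ref{threshold} and \ref{large}(ii). Section \ref{S4} is devoted to Theorem \ref{main}.

\section{Perturbations of EdeS spacetime: lower bound estimates}\label{S2}

\subsection{Normalized variables}

We transport the orthonormal frame $(h_0^{-1/2})_{ij}\partial_j$ parallel along the dust lines and identify tensors with their components in this frame. Time derivatives act on these components. Let $E$ and $B$ be the electric and magnetic parts of the Weyl tensor, which are symmetric and trace-free. The Ricci and Bianchi identities give the standard equations \cite{Ell71,Maa97}
\begin{equation}\label{ellis}
\begin{aligned}
\partial_t\rho&=-\theta\rho, & \partial_tE&=\curl B-\theta E+3\sigma\circ E-\tfrac12\rho\sigma,\\
\partial_tk&=-k^2-E-\big(\tfrac\rho6-\tfrac\Lambda3\big)I,\qquad & \partial_tB&=-\curl E-\theta B+3\sigma\circ B .
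\end{aligned}
\end{equation}
The Gauss and Codazzi equations read
\[
\Ric(h)=E+k^2-\theta k+\tfrac23(\rho+\Lambda)I,\qquad \nabla_lk_{ij}-\nabla_ik_{lj}=\eta_{lim}B_{mj}.
\]

We now rescale. Let $g\doteq a^{-2}h$, and let $e_i$ be $a$ times the frame above, so that it is $g$-orthonormal. From now on $\nabla$, $\curl$ and the curvature tensor $\Rm$ refer to $g$. A prime denotes the derivative in $\tau\doteq\log a$. We put
\begin{gather*}
\lambda\doteq\frac1{aH},\qquad \beta\doteq\frac\Lambda{3H^2}\in[0,1),\qquad \delta\doteq\frac{\rho-\frac43a^{-3}}{3H^2},\qquad (\E,\B)\doteq\frac{(E,B)}{H^2},\\
K\doteq\frac kH-I,\qquad\Theta\doteq\tr K,\qquad\Sigma\doteq\frac\sigma H,\qquad\zeta\doteq\delta-\tfrac23\Theta .
\end{gather*}
Since $H'=-\frac32(1-\beta)H$, the system \eqref{ellis} becomes
\begin{equation}\label{sys}
\begin{aligned}
\delta'&=-(1-\beta)\Theta-3\beta\delta-\Theta\delta,\\
\Theta'&=-\tfrac12(1+3\beta)\Theta-\tfrac32\delta-|K|^2,\\
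\Sigma'&=-\tfrac12(1+3\beta)\Sigma-\E-\tfrac23\Theta\Sigma-\Sigma\circ\Sigma,\\
\E'&=\lambda\curl\B-\tfrac32(1-\beta)\Sigma-3\beta\E-\Theta\E+3\Sigma\circ\E-\tfrac32\delta\Sigma,\\
\B'&=-\lambda\curl\E-3\beta\B-\Theta\B+3\Sigma\circ\B .
\end{aligned}
\end{equation}
Write $U\doteq(\delta,\Theta,\Sigma)$, $W\doteq(\E,\B)$ and $X\doteq(U,W)$. The first two equations are equivalent to
\begin{equation}\label{scalar}
\zeta'=(1-3\beta)\zeta+Q(U),\qquad \Theta'=-\tfrac32(1+\beta)\Theta-\tfrac32\zeta-|K|^2,
\end{equation}
where $Q(U)\doteq\frac23|K|^2-\Theta\delta$. Thus $\zeta$ is the growing mode. The Gauss and Codazzi equations become
\begin{gather}
\Ric(g)=\lambda^{-2}\big(\E-\Sigma+2\zeta I+K^2-\Theta K\big),\label{gauss}\\
\nabla_lK_{ij}-\nabla_iK_{lj}=\lambda^{-1}\eta_{lim}\B_{mj},\qquad \nabla_iK_{ij}=\nabla_j\Theta .\label{codazzi}
\end{gather}
In three dimensions $\Rm$ is a linear function of $\Ric(g)$. Finally, the frame and the connection coefficients $\omega_{lij}\doteq g(\nabla_{e_l}e_i,e_j)$ satisfy
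\begin{equation}\label{frame}
e_i'=-K_{ij}e_j,\qquad \omega_{lij}'=-K_{lm}\omega_{mij}+\lambda^{-1}\eta_{ijm}\B_{ml}.
\end{equation}
The second formula follows from the variation of the Levi-Civita connection and \eqref{codazzi}. In particular, the volume form satisfies $(\mathrm dv)'=\Theta\dd v$, and for any tensor $A$
\begin{equation}\label{comm}
(\nabla A)'=\nabla(A')+K*\nabla A+\nabla K*A .
\end{equation}

\subsection{Energy estimates}

Let $\|\cdot\|$ be the $L^2$ norm with respect to $g$. For a compactly supported tensor $A$ and $0<i<j$, Hamilton's interpolation inequality \cite[\S12]{Ham82} states that
\[
\|\nabla^iA\|_{L^{2j/i}}\leqslant C\|A\|_{L^\infty}^{1-i/j}\|\nabla^jA\|^{i/j},
\]
with $C$ independent of the metric. Together with H\"older's inequality, it gives
\begin{equation}\label{moser}
\|\nabla^iA_1*\nabla^{j-i}A_2\|\lesssim\|A_1\|_{L^\infty}\|\nabla^jA_2\|+\|A_2\|_{L^\infty}\|\nabla^jA_1\|\qquad(0\leqslant i\leqslant j).
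\end{equation}
The Euclidean Sobolev inequalities, applied to $|A|$ and $|\nabla A|$, give
\begin{equation}\label{sob}
\|A\|_{L^6}\lesssim\|\nabla A\|,\qquad\|A\|_{L^\infty}\lesssim\|\nabla A\|^{1/2}\|\nabla^2A\|^{1/2}.
\end{equation}
These constants depend only on the constants in $g\approx\eu$. By \eqref{frame}, the latter are controlled by $h_0$ and $\int\|K\|_{L^\infty}\dd\tau$.

We measure $X$ by the quadratic form
\[
|X|^2\doteq\tfrac32\delta^2+\Theta^2+\tfrac32|\Sigma|^2+|\E|^2+|\B|^2 ,
\]
and set
\[
x_j\doteq\|\nabla^jX\|,\quad u_j\doteq\|\nabla^jU\|,\quad w_j\doteq\|\nabla^jW\|,\quad M\doteq\|U\|_{L^\infty},\quad m\doteq\|X\|_{L^\infty}.
\]
Differential inequalities for norms are understood in integrated form.

\begin{lemma}\label{energy}
Let $N_0\doteq Mx_0$ and $N_j\doteq Mx_j+mu_j+\lambda^{-1}(1+M)\,m\,x_{j-1}$ for $j\geqslant1$. Then, with constants depending only on $j$,
\begin{gather}
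x_j'\leqslant\big(1-\tfrac52\beta\big)x_j+CN_j,\label{ex}\\
w_j'\leqslant Cu_j+CN_j,\label{ew}\\
\|\nabla^j\zeta\|'\leqslant\|\nabla^j\zeta\|+CMu_j,\qquad\|\nabla^j\Theta\|'\leqslant\tfrac32\|\nabla^j\zeta\|+CMu_j .\label{es}
\end{gather}
Moreover, with constants depending only on an upper bound for $M$,
\begin{equation}\label{ell}
u_1\lesssim\|\nabla(\zeta,\Theta)\|+\lambda^{-1}x_0,\qquad u_2\lesssim\|\nabla^2(\zeta,\Theta)\|+\lambda^{-1}x_1+\lambda^{-2}x_0 .
\end{equation}
\end{lemma}

\begin{proof}
We apply $\nabla^j$ to \eqref{sys} and take the $L^2$ product with $\nabla^jX$. Every quadratic term in \eqref{sys} has the form $U*X$. By \eqref{moser}, these terms, the commutators \eqref{comm} and the derivative of the volume form contribute at most $C(Mx_j+mu_j)$ to $x_j'$. For $j=0$ they contribute at most $CMx_0$.

The operator $\curl$ is symmetric in $L^2$, also in the presence of additional indices. Hence the two curl terms cancel, up to
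\[
\lambda[\nabla^j,\curl]W=\lambda\sum_{i=0}^{j-1}\nabla^i\Rm*\nabla^{j-1-i}W .
\]
By \eqref{gauss} and \eqref{moser}, the norm of this expression is at most $C\lambda^{-1}(1+M)mx_{j-1}$. In this way the large factor $\lambda$ disappears.

The remaining linear terms can be written as $(1-\beta)L_0X+\beta L_1X$ with constant matrices $L_0,L_1$. A direct computation gives
\begin{align*}
|X|^2-\langle L_0X,X\rangle&=\tfrac32(\delta+\Theta)^2+\big|\tfrac32\Sigma+\E\big|^2+|\B|^2,\\
-\tfrac32|X|^2-\langle L_1X,X\rangle&=\tfrac14(3\delta+\Theta)^2+\tfrac14\Theta^2+\tfrac34|\Sigma+\E|^2+\tfrac34|\E|^2+\tfrac32|\B|^2 .
\end{align*}
Both right-hand sides are nonnegative, which proves \eqref{ex}. The same argument for the last two equations of \eqref{sys} gives \eqref{ew}. For \eqref{scalar}, whose quadratic terms have the form $U*U$, it gives \eqref{es}.

To prove \eqref{ell}, let $A_{ij}$ be a tensor, possibly with additional indices. Two integrations by parts yield
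\[
\|\nabla A\|^2=\tfrac12\|\nabla_lA_{ij}-\nabla_iA_{lj}\|^2+\|\nabla_iA_{ij}\|^2+\int\Rm*A*A\dd v .
\]
By \eqref{gauss}, $\|\Rm\|\lesssim\lambda^{-2}x_0$. Taking $A=K$ and using \eqref{codazzi}, we obtain the first estimate. For $A=\nabla K$, commuting derivatives in \eqref{codazzi} produces terms $\Rm*K$. Therefore
\[
\|\nabla^2K\|^2\lesssim\lambda^{-2}x_1^2+\|\nabla^2\Theta\|^2+\|\Rm\|^2+\|\Rm\|\,\|\nabla K\|_{L^4}^2 .
\]
Since $\|\nabla K\|_{L^4}^2\lesssim M\|\nabla^2K\|$, the second estimate follows.
\end{proof}

\subsection{Continuation criterion}

\begin{proposition}\label{cont}
If $T<\infty$, then $m$ is unbounded on $[1,T)$.
\end{proposition}

\begin{proof}
Suppose that $m$ is bounded. Then $g\approx\eu$, and \eqref{ex} shows by induction that every $x_j$ is bounded. By \eqref{sob}, all covariant derivatives of $X$ are bounded.

The coordinate derivatives of $(e,\omega)$ of order $j$ are controlled, through \eqref{frame}, by those of $X$ up to order $j$. The coordinate derivatives of $X$ of order $j+1$ are controlled by its covariant derivatives and by the derivatives of $(e,\omega)$ up to order $j$. Thus all of them are bounded, and the equations bound the time derivatives.

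The solution therefore extends smoothly to $t=T$. There it satisfies the constraints, has positive density and equals the background outside a compact set. The local theory extends it beyond $T$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}(i)]
Suppose that the curvature is bounded, so that $\rho,E,B$ are bounded. Let the matrix $J$ solve $\partial_tJ=kJ$, $J(1)=I$. By \eqref{ellis},
\[
\partial_t^2J=-\big(E+(\tfrac\rho6-\tfrac\Lambda3)I\big)J,\qquad\det J=\rho_0/\rho .
\]
Hence $J$, $\partial_tJ$ and $J^{-1}$ are bounded, and so is $k$. This contradicts Proposition \ref{cont}.
\end{proof}

\subsection{Bootstrap argument}

Estimate \eqref{ex} lets all of $X$ grow like $\ep a$. To reach the longer time scale, we use that in \eqref{ell} the waves enter with a factor $\lambda^{-1}$ and one derivative less.

\begin{proposition}\label{boot}
There are absolute constants $A\geqslant1$ and $c_0,\ep_0>0$ with the following property. Let the data be as in Theorem \ref{lower}, and let $\kappa\geqslant A^2\kappa_0$. Then the solution exists for $1\leqslant a\leqslant\min\{c_0/\kappa,\Lambda^{-1/3}\}$, where it satisfies $\frac14\eu\leqslant g\leqslant4\eu$ and
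\begin{equation}\label{bounds}
x_0\leqslant A\ep a,\qquad x_1\leqslant A(\ep a^{1/2}+\kappa a),\qquad x_2\leqslant A(\ep a^{1/4}+\kappa a).
\end{equation}
\end{proposition}

\begin{proof}
In this range $\lambda\approx a^{1/2}$. By \eqref{gauss} and \eqref{codazzi}, at $\tau=0$ we have $x_j\lesssim\ep$ and $\|\nabla^j\zeta\|\lesssim\kappa_0$ for $j\leqslant2$. Assume the asserted bounds on an initial interval. We improve them with implicit constants that do not depend on $A$, provided that $c_0\leqslant A^{-8}$.

Put $y\doteq\kappa a\leqslant c_0$, $f_1\doteq\ep a^{1/2}+y$ and $f_2\doteq\ep a^{1/4}+y$. Note that $\ep a^{1/2}\leqslant y^{1/2}$ and $\int_0^\tau f_j\lesssim f_j(\tau)$. By \eqref{sob},
\[
m\lesssim A\big(\ep a^{3/8}+y^{3/4}\big)\lesssim Ay^{1/2}.
\]
Thus $m+\int_0^\tau m\lesssim A^{-3}$. This improves the bounds for $g$ when $A$ is large. It also gives $x_0\lesssim\ep a$ by \eqref{ex}, and $mx_j\lesssim f_j$ for $j=1,2$.

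Next we estimate the growing mode. Since $y^{3/4}\ep a^{-1/2}\leqslant\kappa y^{1/4}$,
\[
\int_0^\tau a^{-1}m(x_1+x_2)\lesssim A^2\int_0^\tau\big(\ep a^{3/8}+y^{3/4}\big)\big(\ep a^{-1/2}+\kappa\big)\lesssim A^2\big(\ep^2+\kappa c_0^{1/4}\big)\lesssim\kappa .
\]
Hence \eqref{es} gives $\|\nabla^j\zeta\|\lesssim\kappa a$, and then $\|\nabla^j\Theta\|\lesssim f_j$, for $j=1,2$.

Since $\lambda^{-1}x_0\lesssim f_1$, we get $u_1\lesssim f_1$ from \eqref{ell} and $w_1\lesssim f_1$ from \eqref{ew}. Consequently $\lambda^{-1}x_1+\lambda^{-2}x_0\lesssim f_2$, and the same two estimates give $u_2+w_2\lesssim f_2$. For large $A$ this improves \eqref{bounds}. Continuity and Proposition \ref{cont} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\kappa=A^2\kappa_0$ and $a_\Lambda\doteq\Lambda^{-1/3}\in[1,\infty]$, and let $c_1\leqslant c_0$ be a small constant. If $\kappa a_\Lambda>c_1$, the solution exists until $a=c_1/\kappa$. Since $t\approx a^{3/2}$ for $a\leqslant a_\Lambda$, this is the required bound.

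Now let $\kappa a_\Lambda\leqslant c_1$, so that the solution reaches $a=a_\Lambda$. For $\alpha\doteq a/a_\Lambda\geqslant1$ we have
\[
1-\beta\lesssim\alpha^{-3},\qquad\lambda^{-1}\lesssim\alpha\,a_\Lambda^{-1/2}.
\]
The quantity $\mathsf x\doteq a_\Lambda^{-1/2}x_0+x_1+x_2$ is $O(c_1^{1/2})$ at $\alpha=1$, by \eqref{bounds}. As long as $\mathsf x\leqslant1$ and $\frac18\eu\leqslant g\leqslant8\eu$, estimates \eqref{ex} and \eqref{sob} give
\[
\mathsf x'\leqslant\big(-\tfrac32+C\alpha^{-3}\big)\mathsf x+C\alpha\,\mathsf x^2 .
\]
For small $c_1$, a continuity argument yields $\mathsf x\lesssim c_1^{1/2}\alpha^{-3/2}$ and preserves the bounds for $g$. Hence $T=\infty$.

Since $K$ is small, $k$ is positive definite. Along a future directed causal geodesic with affine parameter $s$ we therefore have $\frac{\mathrm d^2t}{\mathrm ds^2}=-k\big(\frac{\mathrm dx}{\mathrm ds},\frac{\mathrm dx}{\mathrm ds}\big)\leqslant0$. On bounded $s$-intervals the geodesic stays in a compact subset of the tangent bundle, so it is future complete.
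\end{proof}

\section{Perturbations of EdeS spacetime: blow-up}\label{S3}

\subsection{An ordinary differential inequality}

The argument in this subsection is the classical one of \cite{Ray55,BJ94}. It plays the role that Kato's lemma has in \cite{Pal20}. Define $\ell>0$ by $\rho=\rho_0\ell^{-3}$, so that $\theta=3\partial_t\ell/\ell$, and put
\[
\mathcal P\doteq\ell^2\big(R(h)-|\sigma|^2\big)=\frac{2\rho_0}\ell+2\Lambda\ell^2-6(\partial_t\ell)^2 .
\]
The trace of the equation for $k$ in \eqref{ellis} gives
\begin{equation}\label{ray}
\partial_t^2\ell=-\frac{\rho_0}{6\ell^2}+\frac13\big(\Lambda-|\sigma|^2\big)\ell,\qquad\partial_t\mathcal P=\frac43\ell^2\theta|\sigma|^2 .
\end{equation}

\begin{lemma}\label{kato}
Suppose that at some point $(t_1,x)$ and for some $p>0$ we have $\mathcal P\geqslant p$, $p\ell<4\rho_0$ and $256\Lambda\rho_0^2\leqslant p^3$. Then $T\leqslant t_1+80\rho_0(x)p^{-3/2}$.
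\end{lemma}

\begin{proof}
Let $L\doteq4\rho_0/p$, so that $\ell(t_1)<L$ and $\Lambda L^3\leqslant\rho_0/4$. As long as $\ell\leqslant L$ we have $\partial_t^2\ell\leqslant-\rho_0/(12L^2)$.

Suppose that $\ell$ first reaches $L$ at a time $t_2>t_1$. By concavity $\theta\geqslant0$ on $[t_1,t_2]$, and so $\mathcal P(t_2)\geqslant p$. But $\mathcal P(t_2)\leqslant2\rho_0/L+2\Lambda L^2\leqslant\frac58p$, a contradiction. Hence $0<\ell<L$ on $[t_1,T)$.

At the midpoint of a subinterval of length $D$, the bound for $\partial_t^2\ell$ gives $\ell\geqslant\rho_0D^2/(96L^2)$. Thus $D^2\leqslant96L^3/\rho_0$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}(ii)]
On each dust line, $\ell$ is positive and strictly concave on $[1,\infty)$, so $\theta>0$. Lemma \ref{kato} with small $p$ shows that $\mathcal P\leqslant0$. For $|x|\geqslant r_0$ we have $\mathcal P(1,x)=0$, and \eqref{ray} forces $\sigma(t,x)=0$ for all $t$. The first equation in \eqref{ray} then gives $\ell=t^{2/3}$, and therefore $h=t^{4/3}\eu$.
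\end{proof}

\subsection{The linearized problem}

Consider a family of data, with $\Lambda\to0$ as $\ep\to0$. On a fixed time interval, Proposition \ref{boot} gives $m=O(\ep)$, and \eqref{ex} gives $x_j=O(\ep)$ for all $j$. As in the proof of Proposition \ref{cont}, it follows that $X$, $\omega$ and $e_i-\partial_i$ are $O(\ep)$ with all their derivatives. By compactness and uniqueness for the linear system,
\begin{equation}\label{lin}
X/\ep\to X^{(1)}\quad\text{in $\mathcal C^\infty$ on bounded time intervals.}
\end{equation}
Here $X^{(1)}$ solves \eqref{sys} and \eqref{codazzi} with $\beta=0$, $g=\eu$ and without the quadratic terms, and $\sigma^{(1)}=H\Sigma^{(1)}$.

\begin{lemma}\label{radiation}
For a family of type II, $\sigma^{(1)}$ does not vanish identically on $[1,\infty)\times\{|x|>r_0\}$.
\end{lemma}

\begin{proof}
By \eqref{gauss} and \eqref{scalar}, $\zeta^{(1)}\equiv0$. Hence the linearized Ricci tensor of $g$ is $S\doteq\lambda^{-2}(\E^{(1)}-\Sigma^{(1)})$. It is trace-free, and it is divergence-free by the contracted Bianchi identity. By \eqref{codazzi}, the tensor $G\doteq\lambda^{-1}\B^{(1)}=\curl\Sigma^{(1)}$ has the same two properties. On such tensors $\curl^2=-\Delta$. The linearized system gives
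\[
S'=\curl G,\qquad G'=-\tfrac32G-\lambda^2\curl S .
\]
Eliminating $G$, we find the linear part of \eqref{model}:
\[
S_{tt}-t^{-4/3}\Delta S+2t^{-1}S_t=0 .
\]

Suppose that $\Sigma^{(1)}=0$ for $|x|>r_0$ and all $t$. Then $\E^{(1)}$ vanishes there by the third equation of \eqref{sys}, and so does $S$. Fix a unit vector $n$, put $\xi=3t^{1/3}$, and let $f(\xi,s)$ be the integral of a component of $S$ over the plane $x\cdot n=s$. Then
\[
f_{\xi\xi}+4\xi^{-1}f_\xi=f_{ss}\quad(\xi>3),\qquad f=0\quad\text{for }|s|>r_0 .
\]
This equation is also hyperbolic with $s$ as the evolution variable. Finite propagation speed in that direction gives $f=0$ for $\xi>3+2r_0$. The Radon transform is injective, so $S=0$ for large $t$, and hence for all $t\geqslant1$.

Then $\curl G=0$, so $G$ is harmonic. Having compact support, it vanishes. At $t=1$ the identities $S=G=0$ say that the family is of type III.
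\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
Theorem \ref{lower} applies with $\kappa_0\lesssim\ep^\nu$. It gives the lower bound and the global existence.

For the upper bound, let $\Lambda\leqslant\ep^{3\nu}$. We claim that $\mathcal P(t_1,x)\geqslant c'\ep^\nu$ at some point independent of $\ep$. For type I, the function $P_1=\partial_i\partial_jh^{(1)}_{ij}-\Delta\tr h^{(1)}$ has integral zero. It is therefore positive somewhere, and $\mathcal P(1,x)=\ep P_1(x)+O(\ep^2)$. For type II and $|x|>r_0$, \eqref{ray} and \eqref{lin} give
\[
\mathcal P(t_1,x)=\frac83\ep^2\int_1^{t_1}t^{1/3}|\sigma^{(1)}(t,x)|^2\dd t+o(\ep^2),
\]
and the claim follows from Lemma \ref{radiation}. Lemma \ref{kato} with $p=c'\ep^\nu$ now yields $T\lesssim\ep^{-3\nu/2}$ when $\Lambda\leqslant c\,\ep^{3\nu}$.
\end{proof}

\section{Perturbations of EdeS spacetime: exact asymptotics}\label{S4}

In this section $\Lambda=0$, so that $\beta=0$ and $\lambda=\frac32a^{1/2}$. We put $b\doteq\ep^\nu a$. A prime then also means $b\,\partial_b$.

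\subsection{The limit problem}

We use the following spaces on $\R^3$:
\[
\mathcal L\doteq L^{12/5}\cap L^6,\qquad Y\doteq\{f\in L^{12}:\partial f\in\mathcal L\},\qquad\|f\|_Y\doteq\|\partial f\|_{\mathcal L}.
\]
By the Sobolev inequalities, $Y$ is a Banach algebra of bounded continuous functions. The Riesz transforms are bounded on $Y$.

Call $\Phi$ \emph{admissible} if it is a $\mathcal C^1$ diffeomorphism of $\R^3$ such that $\Phi(0)=0$ and $(\partial\Phi)^{\pm1}$ are bounded. Admissible maps form an open set for the norm $\|\partial\Phi\|_{L^\infty}$. For such a map, let $\bar e_i$ be the coordinate vector fields of $y=\Phi(x)$, and put
\[
\mathcal T_\Phi f\doteq\big(\partial^2\Delta^{-1}(f\circ\Phi^{-1})\big)\circ\Phi .
\]
The matrix $A=\mathcal T_\Phi f$ is symmetric, has trace $f$, and satisfies $\bar e_lA_{ij}=\bar e_iA_{lj}$.

\begin{lemma}\label{CZ}
For every symmetric matrix $A$ with entries in $Y$,
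\begin{equation}\label{cz}
\|A\|_Y\lesssim\|\tr A\|_Y+\|\bar e_lA_{ij}-\bar e_iA_{lj}\|_{\mathcal L},
\end{equation}
with a constant that depends only on the bounds for $(\partial\Phi)^{\pm1}$. The map $(\Phi,f)\mapsto\mathcal T_\Phi f\in Y$ is locally Lipschitz for admissible $\Phi$ and $f\in Y$.
\end{lemma}

\begin{proof}
The change of variables $y=\Phi(x)$ preserves $\mathcal L$ and $Y$. In the new variables, put $F_{lij}=\partial_lA_{ij}-\partial_iA_{lj}$. Then
\[
\Delta A_{ij}=\partial_lF_{lij}+\partial_iF_{ljl}+\partial_i\partial_j\tr A ,
\]
and \eqref{cz} follows from the Calder\'on--Zygmund inequality. For the second assertion, apply \eqref{cz} in the frame of $\Phi_1$ to $A=\mathcal T_{\Phi_1}f_1-\mathcal T_{\Phi_2}f_2$. This gives $\|A\|_Y\lesssim\|f_1-f_2\|_Y+\|\partial\Phi_1-\partial\Phi_2\|_{L^\infty}\|f_2\|_Y$.
\end{proof}

The Lagrangian form of \eqref{EP} is
\begin{equation}\label{lagr}
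(\partial\Phi)'=\bar K\,\partial\Phi,\qquad\bar\zeta'=\bar\zeta+Q(\bar U),\qquad\bar\Theta'=-\tfrac32(\bar\Theta+\bar\zeta)-|\bar K|^2,\qquad\bar K\doteq\mathcal T_\Phi\bar\Theta .
\end{equation}
Here $\bar U$ consists of $\bar\delta\doteq\bar\zeta+\frac23\bar\Theta$, of $\bar\Theta$ and of the trace-free part of $\bar K$. The matrix $\bar K$ is the gradient of $v$ along the flow, and the equation for $\bar\Theta$ is the divergence of the momentum equation. The condition $\Phi(0)=0$ fixes a time-dependent translation. Note that $\bar e_i'=-\bar K_{ij}\bar e_j$ and $\bar\delta'=-\bar\Theta(1+\bar\delta)$.

For periodic data, solutions starting from $b=0$ were constructed by power series in \cite{ZF14}. We also need to know how they break down.

\begin{proposition}\label{newton}
For every $P\in Y$, system \eqref{lagr} has a unique maximal solution, with $\Phi$ admissible and $\bar U\in Y$, on an interval $(0,b_*(P))$, such that
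\[
\|\bar U\|_Y+\|\partial\Phi-I\|_{L^\infty}=O(b),\qquad\big\|\bar\zeta-\tfrac38bP\big\|_Y=O(b^2)\qquad\text{as }b\to0 .
\]
It satisfies $(1+\bar\delta)\det\partial\Phi=1$. If $b_*=b_*(P)<\infty$, then $\bar\Theta$ is unbounded from below on $(0,b_*)\times\R^3$.
\end{proposition}

\begin{proof}
The matrix $\bar K\partial\Phi=\partial(v\circ\Phi)$ is a gradient. By Lemma \ref{CZ}, \eqref{lagr} is therefore an ordinary differential equation with locally Lipschitz right-hand side, on an open subset of a Banach space. With the conditions at $b=0$ it is equivalent to
\begin{gather*}
\bar\zeta=\tfrac38bP+b\int_0^bQ(\bar U)\frac{\mathrm ds}{s^2},\qquad
\bar\Theta=-\int_0^b\Big(\frac sb\Big)^{3/2}\big(\tfrac32\bar\zeta+|\bar K|^2\big)\frac{\mathrm ds}s,\\
\partial\Phi=I+\int_0^b\bar K\,\partial\Phi\,\frac{\mathrm ds}s .
\end{gather*}
Consider a ball of radius at least $\|P\|_Y+1$ for the norm
\[
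\sup_{0<b\leqslant b_0}b^{-1}\big(\|\bar\zeta\|_Y+\gamma\|\bar\Theta\|_Y+\gamma^2\|\partial\Phi-I\|_{L^\infty}\big).
\]
On this ball the linear terms have Lipschitz constant $O(\gamma)$, and the nonlinear ones $O_\gamma(b_0)$. Choosing first $\gamma$ and then $b_0$ small, we obtain a contraction. This proves existence and uniqueness. The product $(1+\bar\delta)\det\partial\Phi$ has derivative zero and tends to $1$ as $b\to0$.

Suppose that $b_*<\infty$ and that $\bar\Theta$ is bounded from below. We work on $[b_*/2,b_*)$. There $0<1+\bar\delta\leqslant C$. The equation $\bar\Theta'=-\frac12\bar\Theta-\frac32\bar\delta-|\bar K|^2$ shows that $\bar\Theta$ is also bounded from above. Integrating it, we get
\begin{equation}\label{L2t}
\sup_x\int_{b_*/2}^{b_*}|\bar K(b,x)|^2\dd b<\infty .
\end{equation}
Hence $(\partial\Phi)^{\pm1}$ are uniformly bounded, and $\|\bar K\|_Y\lesssim\|\bar\Theta\|_Y$ by \eqref{cz}.

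Now differentiate the equations for $V\doteq(\bar\delta,\bar\Theta)$ in $x$. This gives $|(\partial V)'|\lesssim|\partial V|+|\bar K||\partial\bar K|$. By Gronwall's inequality, the Cauchy--Schwarz inequality and \eqref{L2t}, for almost every $x$
\[
|\partial V(b,x)|\lesssim|\partial V(b_*/2,x)|+\Big(\int_{b_*/2}^b|\partial\bar K(s,x)|^2\dd s\Big)^{1/2}.
\]
Both exponents in $\mathcal L$ exceed $2$, so Minkowski's inequality yields
\[
\|V(b)\|_Y^2\lesssim1+\int_{b_*/2}^b\|V(s)\|_Y^2\dd s .
\]
Thus $V$ is bounded in $Y$. The solution has a limit at $b_*$ with $\Phi$ admissible, and it can be continued. This contradicts maximality.
\end{proof}

\subsection{Identification of the profile}

We apply Proposition \ref{boot} with $\ep$ replaced by $C\ep$ and with $\kappa=C\ep^\nu$. For some $b_0>0$ it gives
\begin{equation}\label{apriori}
g\approx\eu,\qquad x_0\lesssim\ep a,\qquad x_1\lesssim\ep a^{1/2}+b,\qquad x_2\lesssim\ep a^{1/4}+b
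\end{equation}
for $b\leqslant b_0$.

\begin{lemma}\label{match}
We have $P_\nu\in Y$. For each fixed $\tau_0\geqslant0$,
\[
\limsup_{\ep\to0}\big\|b^{-1}\zeta-\tfrac38P_\nu\big\|_Y\Big|_{\tau=\tau_0}\leqslant C\mathrm e^{-\tau_0/8},
\]
with $C$ independent of $\tau_0$. Moreover, $\|\zeta-\frac38bP_\nu\|_Y=O(\ep^2)$ on $[0,\tau_0]$.
\end{lemma}

\begin{proof}
By \eqref{scalar} and the trace of \eqref{gauss},
\begin{equation}\label{duhamel}
\mathrm e^{-\tau}\zeta(\tau)=\tfrac38R(h_\ep)+\tfrac19\Theta(0)^2-\tfrac16|\Sigma(0)|^2+\int_0^\tau\mathrm e^{-s}Q(U(s))\dd s .
\end{equation}
For $\nu=1$ the lemma follows from this identity and \eqref{lin}.

Let $\nu=2$. We divide \eqref{apriori} by $\ep$ and let $\ep\to0$ at a fixed time. By \eqref{sob} we obtain $\|U^{(1)}\|_Y\lesssim a^{1/2}$ and $\|U^{(1)}\|_{L^\infty}\lesssim a^{3/8}$, so that $\|Q(U^{(1)})\|_Y\lesssim a^{7/8}$. By \eqref{lin}, the right-hand side of \eqref{duhamel} divided by $\ep^2$ converges in $Y$. Its limit is within $C\mathrm e^{-\tau/8}$ of
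\[
\tfrac38R(h_\ep)^{(2)}+\tfrac19\Theta^{(1)}(0)^2-\tfrac16|\Sigma^{(1)}(0)|^2+\int_0^\infty\mathrm e^{-s}Q(U^{(1)}(s))\dd s .
\]
Since $\zeta^{(1)}=0$, we have $\Theta^{(1)}(s)=\mathrm e^{-3s/2}\Theta^{(1)}(0)$ and $Q(U^{(1)})=\frac23|\Sigma^{(1)}|^2-\frac49(\Theta^{(1)})^2$. The terms containing $\Theta^{(1)}$ therefore cancel. Substituting $\mathrm e^s=t^{2/3}$ and $\Sigma^{(1)}=\frac32t\sigma^{(1)}$, we find that the expression equals $\frac38P_2$.
\end{proof}

\subsection{Convergence up to the collapse time}

We first show that the Weyl tensor remains under control as long as $U$ is bounded, even when $U$ is large.

\begin{lemma}\label{beyond}
Let $b_1,M_1>0$. For small $\ep$, the bounds \eqref{apriori} hold on every initial interval of existence on which $b\leqslant b_1$ and $M\leqslant M_1$. The constants depend on $b_1$ and $M_1$, but not on $\ep$.
\end{lemma}

\begin{proof}
The range $b_0\leqslant b\leqslant b_1$ has bounded length in $\tau$. Hence $g\approx\eu$, and \eqref{ex} gives $x_0\lesssim\ep a$. In particular $\lambda^{-1}x_0\lesssim1$.

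Assume that $\lambda^{-1}x_1\leqslant1$, which is true at $b=b_0$ for small $\ep$. Then \eqref{es}, \eqref{ell} and Gronwall's inequality bound $u_1$ and $u_2$. By \eqref{sob}, $m\lesssim1+w_1+w_2$. Therefore \eqref{ew} gives $(w_1+w_2)'\lesssim1+w_1+w_2$, and so $x_1+x_2\lesssim1$. Since $\lambda^{-1}=O(\ep^{\nu/2})$ in this range, the assumption is improved.
\end{proof}

\begin{proposition}\label{conv}
Let $(\Phi,\bar U)$ be the solution from Proposition \ref{newton} with $P=P_\nu$, and let $b_1<b_*(P_\nu)$. For small $\ep$ the solution to \eqref{einstein} exists until $b=b_1$, and
\[
\sup_{\ep^\nu\leqslant b\leqslant b_1}\big(\|U-\bar U\|_Y+\|e-\bar e\|_{L^\infty}\big)\to0\qquad\text{as }\ep\to0 .
\]
\end{proposition}

\begin{proof}
Let $M_1\doteq1+\sup_{b\leqslant b_1}\|\bar U\|_{L^\infty}$. We work on the maximal initial interval of existence on which $b\leqslant b_1$ and $M\leqslant M_1$. Constants may depend on $b_1$.

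\emph{Step 1: the relativistic terms are small.} Put $r\doteq\ep a^{1/2}$ if $\nu=1$, and $r\doteq\ep a^{3/8}$ if $\nu=2$. In both cases
\[
\ep\leqslant r\lesssim\ep^{1/4},\qquad r\leqslant b^{1/2},\qquad\int_0^\tau r\lesssim r .
\]
By Lemma \ref{beyond}, $x_1\lesssim\ep a$ if $\nu=1$, and $x_1\lesssim\ep a^{1/2}$ if $\nu=2$. Interpolation between $L^2$ and $L^6$ gives
\[
\lambda^{-1}\|\B\|_{\mathcal L}\lesssim a^{-1/2}\big(x_0^{3/4}x_1^{1/4}+x_1\big)\lesssim r .
\]
Also $m\lesssim x_1+x_2\lesssim b^{1/2}$, which has bounded integral in $\tau$. Thus \eqref{frame} yields $\|\omega\|_{\mathcal L}\lesssim r$. Since $e_lU=\nabla_lU+\omega*U$, we obtain from \eqref{codazzi}
\begin{equation}\label{almost}
\|U\|_Y\lesssim b^{1/2},\qquad\|e_lK_{ij}-e_iK_{lj}\|_{\mathcal L}\lesssim r .
\end{equation}

\emph{Step 2: reduction to the growing mode.} Let $d\doteq\|U-\bar U\|_Y$ and $D\doteq\int_0^\tau d$. The equations for the two frames give $\|e-\bar e\|_{L^\infty}\lesssim\ep+D$. We apply \eqref{cz} to $K-\bar K$ and use \eqref{almost}. The result is
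\[
d\lesssim\|\zeta-\bar\zeta\|_Y+\|\Theta-\bar\Theta\|_Y+r+b^{1/2}D .
\]
The equations for $\Theta$ and $\bar\Theta$ in \eqref{scalar} and \eqref{lagr} give
\[
\|\Theta-\bar\Theta\|_Y\lesssim\ep+\int_0^\tau\|\zeta-\bar\zeta\|_Y+b^{1/2}D .
\]
Fix a large $\tau_0$. Let $z(\tau)$ be the supremum of $b^{-1}\|\zeta-\bar\zeta\|_Y$ over $[\tau_0,\tau]$, with $z=0$ for $\tau<\tau_0$. On $[0,\tau_0]$ we have $\|\zeta-\bar\zeta\|_Y=O(\ep^2)$ by Lemma \ref{match}. Hence $\|\zeta-\bar\zeta\|_Y\leqslant r+bz$ on the whole interval, once $\ep$ is small. It follows that $D'=d\lesssim r+bz+b^{1/2}D$. Since $z$ is nondecreasing, Gronwall's inequality gives
\begin{equation}\label{dbound}
d+D\lesssim r+bz,
\end{equation}
with a constant independent of $\tau_0$.

\emph{Step 3: the growing mode.} We have $\big((\zeta-\bar\zeta)/b\big)'=\big(Q(U)-Q(\bar U)\big)/b$. Since $\|\bar U\|_Y\lesssim b$, the norm of the right-hand side is $O(d+d^2/b)$. As long as $z\leqslant1$, \eqref{dbound} therefore implies
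\[
z(\tau)\leqslant z(\tau_0)+C\int_{\tau_0}^\tau\Big(r+\frac{r^2}b+bz\Big).
\]
The integral of $r^2/b$ is $O(\ep|\log\ep|)$ if $\nu=1$, and $O(\mathrm e^{-\tau_0/4})$ if $\nu=2$. Lemma \ref{match} and Gronwall's inequality give
\[
z\leqslant C\mathrm e^{-\tau_0/8}+o(1)\qquad\text{as }\ep\to0 .
\]
For large $\tau_0$ this justifies the assumption $z\leqslant1$ by continuity.

The functions $d$ and $D$ do not depend on $\tau_0$, which is arbitrary. So \eqref{dbound} shows that they tend to zero uniformly. In particular, $M\leqslant M_1-\frac12$ for small $\ep$. As $m$ is bounded, Proposition \ref{cont} shows that our interval reaches $b=b_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $b_*=b_*(P_\nu)$. The frames $e$ and $\bar e$ are orthonormal for $t^{-4/3}h$ and $\Phi^*\eu$, respectively, and $1+\delta=\frac34t^2\rho$. Hence Proposition \ref{conv} proves the convergence statement, as well as
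\[
\liminf_{\ep\to0}\ep^{3\nu/2}T(\ep)\geqslant b_*^{3/2}.
\]
For types I and II, this inequality and Theorem \ref{threshold} show that $b_*<\infty$.

It remains to prove the opposite inequality when $b_*<\infty$. Let $N>0$. By Proposition \ref{newton} there are $b_1<b_*$ and $x$ with $\bar\Theta(b_1,x)\leqslant-N-4$. Let $t_1\doteq(b_1\ep^{-\nu})^{3/2}$. For small $\ep$, Proposition \ref{conv} gives
\[
\theta(t_1,x)=H(3+\Theta)\leqslant-\frac{2N}{3t_1}.
\]
By \eqref{ellis}, $\partial_t\theta\leqslant-\theta^2/3$, and so $T\leqslant t_1\big(1+\frac9{2N}\big)$. Consequently
\[
\limsup_{\ep\to0}\ep^{3\nu/2}T(\ep)\leqslant\Big(1+\frac9{2N}\Big)b_*^{3/2}.
\]
We conclude by letting $N\to\infty$.
\end{proof}

\section{Final remarks}

The blow-up results for \eqref{model} in \cite{GY20,Pal20} combine the positivity of $|\varphi|^p$ with sign conditions on the data. For \eqref{einstein} the positive term is $|\sigma|^2$ in \eqref{ray}, and no sign condition is needed. Every dust particle of the EdeS spacetime is marginally bound, that is, $\mathcal P=0$. Any passing wave makes $\mathcal P$ positive. This effect is quadratic, which explains the second time scale $\ep^{-3}$.

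Estimate \eqref{ex} and Lemma \ref{kato} also hold on the torus $\mathbb T^3$. There \eqref{ex} and the Sobolev inequality give $x_0+x_1+x_2\lesssim\ep a$ as long as $\ep a$ is small, and $P_1$ again has integral zero. Hence $T\approx\ep^{-3/2}$ for periodic families of type I when $\Lambda=0$. We have not proved the exact asymptotics in that setting.

Two further questions remain open. We do not treat dust with vorticity, which enters \eqref{ray} with the opposite sign. Also, Theorem \ref{large}(i) does not describe the singularity. One expects a shell crossing, with infinite density, for generic profiles.

\end{document}
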